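\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\LCS}{\textsf{LCS}}
\newcommand{\col}{\mathsf{col}}
\newcommand{\eq}{\mathsf{eq}}
\newcommand{\zero}{\mathsf{zero}}
\newcommand{\first}{\mathsf{first}}
\newcommand{\keep}{\mathsf{keep}}
\newcommand{\out}{\mathsf{out}}

\title{Longest Common Substring and Element Distinctness\\
in $n/\tau$ Space and $n\tau^{\varepsilon}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two problems that are easy once the input is indexed, in a setting
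where the index does not fit in memory. The input has length $n$ and is
read-only, and the working space is $\Oh(n/\tau)$ words. One problem is to find
a longest common substring of two strings. The other is to count the distinct
values of an array exactly, which includes element distinctness. Up to
logarithmic factors, the best known running time was $n\tau$ for both problems,
and $n\sqrt{\tau}$ for element distinctness.

We show that for every $\varepsilon>0$ there is $\delta>0$ such that, for all
$\tau\le n^{\delta}$, both problems have Monte Carlo algorithms running in
$\Ot(n\tau^{\varepsilon})$ time. Thus the factor saved in space can be an
arbitrarily large power of the factor lost in time. We also show that
$n/2^{\Omega(\log^{1/6}n)}$ words suffice with only $\Ot(n)$ accesses to the
input. The algorithms never bring equal values together. They evaluate a
low-degree polynomial on several distorted copies of the grouped input, each of
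which is cheap to generate, and obtain the exact answer by interpolation.
\end{abstract}

\section{Introduction}\label{sec:intro}

A suffix tree answers many questions about a text in linear time, but it
occupies a linear number of words. Work on text indexing in small space asks
what remains possible when the text, of length $n$, is read-only and only
$\Oh(n/\tau)$ words may be written. For a \emph{sample} of $n/\tau$ suffixes the
answer is known. Their sparse suffix tree can be built in $\Oh(n)$ time, by a
Monte Carlo algorithm of Gawrychowski and Kociumaka~\cite{GK17} and by a
Las Vegas algorithm of Birenzwige, Golan and Porat~\cite{BGP20}, which is based
on locally consistent parsing. Kosolobov and Sivukhin~\cite{KS24} achieved the
same time deterministically when $n/\tau=n^{\Omega(1)}$.

This paper concerns questions that involve \emph{all} the suffixes. The standard
approach handles them in $\tau$ batches and takes about $n\tau$ time. If the
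suffixes must be listed in sorted order, then this is essentially optimal over
integer alphabets: such a list sorts the letters, and sorting takes
$\Omega(n\tau/\log n)$ time in this much space~\cite{BC82,Beame91}. The lower
bound counts outputs, however, and it says nothing about questions with a short
answer. We consider two such questions.

The first is the Longest Common Substring (\LCS) problem, the classical
application of suffix trees~\cite{Weiner73}. Starikovskaya and
Vildh{\o}j~\cite{SV13} initiated its study in sublinear space, and Kociumaka,
Starikovskaya and Vildh{\o}j~\cite{KSV14} obtained $\Oh(n\tau)$ time for all
$\tau$. Using the partitioning sets of~\cite{BGP20}, Ben-Nun, Golan, Kociumaka
and Kraus~\cite{BGKK20} obtained $\Ot(n\tau/L+n)$ time when the answer has length
$L\ge1$. To our knowledge, no polynomial improvement was known in the worst case.

The second is to count the distinct values in an array. Its best-known special
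case is \emph{element distinctness}, which asks whether the count equals $n$.
Sorting solves both in $\Ot(n\tau)$ time~\cite{PR98}, and deterministic
comparison algorithms can improve on this by at most a factor
$n^{o(1)}$~\cite{Yao94}. Beame, Clifford and Machmouchi~\cite{BCM13} solved
element distinctness in $\Ot(n\sqrt\tau)$ time by cycle finding. They assumed
free access to a random hash function, an assumption later removed
in~\cite{CJWW22,LZ23}. Cycle finding slows down when many values are
repeated~\cite{BGNV17}, so this bound does not extend to exact counting or to
\LCS. In the other direction, Beame, Saks, Sun and Vee~\cite{BSSV03} proved that
element distinctness with $M$ bits of memory requires
$\Omega\bigl(n\sqrt{\log(n/M)/\log\log(n/M)}\bigr)$ accesses to the input. This
left open whether the slowdown must be at least some fixed power of $\tau$.

\subsection{Our Contribution}

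We show that no such power exists. All our algorithms run on the word RAM, have
worst-case time and space bounds, and are correct with high probability. They
use no random oracle. Appendix~\ref{app:table} compares them with earlier
algorithms.

\paragraph{Substring problems.}
Our main result for strings is the following.

\begin{theorem}\label{thm:lcs}
For every $\varepsilon>0$ there is $\delta>0$ such that, for all
$1\le\tau\le n^{\delta}$, each of the following can be computed with high
probability in $\Ot(n\tau^{\varepsilon})$ time using $\Oh(n/\tau)$ words:
\begin{enumerate}
\item a longest common substring of two strings of total length $n$;
\item a longest repeated substring of a string of length $n$;
\item the number of distinct substrings of a given length in a string of
length $n$.
\end{enumerate}
\end{theorem}

It follows that the trade-off of~\cite{KSV14} can be improved polynomially at
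every polynomial space bound.

\begin{corollary}\label{cor:allspace}
For every constant $0<x<1$ there is $\eta>0$ such that \LCS{} can be solved with
high probability in $\Oh(n^{2-x-\eta})$ time using $\Oh(n^{x})$ words.
\end{corollary}

\paragraph{Distinct elements.}
The substring algorithms rest on a counting algorithm with the same bounds.

\begin{theorem}\label{thm:distinct}
For every $\varepsilon>0$ there is $\delta>0$ such that, for all
$1\le\tau\le n^{\delta}$, the exact number of distinct values in an array of $n$
integers of $\Oh(\log n)$ bits can be computed with high probability in
$\Ot(n\tau^{\varepsilon})$ time using $\Oh(n/\tau)$ words.
\end{theorem}

In particular, the trade-off of~\cite{BCM13} is not optimal. More generally, no
lower bound $\Omega(n\tau^{c})$ with a constant $c>0$ can hold for randomized
element distinctness throughout the range of $\tau$. The proof gives
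$\delta=\Omega(\varepsilon^2/\log^2(1/\varepsilon))$. Hence, for small constant
$\delta$, space $n^{1-\delta}$ allows time
$n^{1+\Oh(\delta^{3/2}\log(1/\delta))}$. The earlier exponents were $1+\delta$
for \LCS{} and $1+\delta/2$ for element distinctness.

\paragraph{Accesses to the input.}
The lower bounds quoted above count accesses to the input. In this measure, a
polylogarithmic overhead already buys a super-polylogarithmic saving in space.

\begin{theorem}\label{thm:reads}
All the problems in Theorems~\ref{thm:lcs} and~\ref{thm:distinct} can be solved
with high probability using $n/2^{\Omega(\log^{1/6}n)}$ words, $n^{1+o(1)}$ time,
and $\Ot(n)$ accesses to the input.
\end{theorem}

These results are asymptotic: the hidden powers of $\log n$ are large, and in
Theorems~\ref{thm:lcs} and~\ref{thm:distinct} they depend on $\varepsilon$. We do
not obtain deterministic algorithms, and we do not improve on~\cite{BCM13} when
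the space is very small.

\subsection{Algorithmic Overview}\label{sec:overview}

Fingerprints reduce the substring problems to counting distinct keys in a
sequence, so we describe the counting algorithm.

\paragraph{Rows and columns.}
Cut the sequence into $B$ intervals, called \emph{rows}, and hash the keys into
\emph{columns}. A cell of the resulting table holds the keys of one row that
hash to one column. Equal keys share a column, so the answer is a sum over the
columns. A row is cheap to generate, whereas a column depends on the whole
input. With memory for a $1/K$ fraction of the table, generating all the columns
takes $K$ scans. Our algorithm computes the sum without generating them.

\paragraph{A polynomial of low degree.}
Modulo a small prime, the number of distinct keys in a column is given by a
polynomial $\Phi$ of polylogarithmic degree in the bits of the column. The
polynomial simulates a constant number of rounds of routing, and it removes
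duplicates in each round. It therefore also has a circuit whose size is not much
larger than the column.

\paragraph{Columns depend on nearby rows.}
Split the table into $B\times B$ squares, and label the rows and columns of each
square by the vertices of a hypercube. We compute a linear sketch whose size is
a $1/K$ fraction of the table. Given the sketch, column $\beta$ is a linear
function of the rows $\beta\oplus\Delta$, where the \emph{displacement} $\Delta$
has ones in at most a $1/w$ fraction of the coordinates. Here $w$ is a large
constant.

Now choose $\log K$ random coordinates, and process together the columns that
agree on them. These columns fit in memory. A typical displacement changes only
about $(\log K)/w$ of the chosen coordinates. If all the displacements were
typical, the columns of a batch would need nearly the same rows, and all the
batches together would cost only $K^{\Oh((\log w)/w)}$ scans.

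\paragraph{Removing the atypical displacements.}
Every choice of coordinates has atypical displacements. But each displacement is
atypical for very few choices. We therefore make polylogarithmically many
choices and associate a nonzero field element $z_j$ with the $j$th one. We
multiply the contribution of $\Delta$ by a low-degree polynomial $\pi_\Delta(z)$,
which equals $1$ at $0$ and vanishes at $z_j$ whenever $\Delta$ is atypical for
the $j$th choice. This gives a table that depends on $z$. At $z=0$ it is the true
table, and at each $z_j$ its columns are cheap to generate. The sum of $\Phi$
over its columns is a low-degree polynomial in $z$, so its values at the points
$z_j$ determine the answer.

\paragraph{Origins of the ideas.}
The decomposition into a sketch and nearby rows is a form of matrix
non-rigidity. We prove it with the approximation of parity used by Alman and
Williams~\cite{AW17}. Non-rigidity of matrices of the form $f(x+y)$ is studied
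in~\cite{DE19,DL20}. Combining a short common message with partial access to the
data is also the idea of coded caching~\cite{MN14}. Sampling coordinates is the
locality-sensitive hashing of Indyk and Motwani~\cite{IM98}. The polynomials
$\pi_\Delta$ are those used by Cramer, Damg{\aa}rd and Ishai~\cite{CDI05} to
convert replicated secret shares into Shamir shares, and evaluating a polynomial
through its values on shares is the method of Beaver and
Feigenbaum~\cite{BF90}. Cook and Mertz~\cite{CM24} used interpolation to save
space in tree evaluation; see also~\cite{HPR26}. The polynomial $\Phi$ combines
randomized routing~\cite{Valiant82} with the probabilistic polynomials of
Razborov and Smolensky~\cite{Razborov87,Smolensky87}. Our contribution is the
combination, in which each share is obtained with few reads. Recent work
circumvents time-space lower bounds with a large catalytic
memory~\cite{KKK26,MSW26}. We use no memory of that kind.

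\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:strings}
reduces all our results to a counting lemma. Section~\ref{sec:poly} constructs
$\Phi$, Section~\ref{sec:sketch} constructs the sketch, and
Section~\ref{sec:eval} combines them. Section~\ref{sec:reads} adjusts the
parameters for Theorem~\ref{thm:reads}.

\section{Preliminaries}\label{sec:prelim}

We use a word RAM with words of $\Theta(\log n)$ bits. The input is read-only and
is not charged to the space. Letters are integers bounded by $n^{\Oh(1)}$, and a
substring is reported by its position and length. Logarithms are binary,
$[k]=\{1,\dots,k\}$, and $\Ot$ hides factors $\log^{\Oh(1)}n$. \emph{With high
probability} means with probability at least $1-n^{-c}$, where the constant $c$
may be prescribed arbitrarily. We assume throughout that $n$ is sufficiently
large. The number of distinct keys in a sequence $X$ is denoted by $F_0(X)$.

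\paragraph{Fingerprints.}
For a prime $q$ larger than every letter and a random $y\in\F_q$, the
Karp--Rabin fingerprint~\cite{KR87} of a string $U$ of length $L$ is
$\sum_{i=1}^{L}U[i]y^{L-i}\bmod q$. If $q$ is a sufficiently large polynomial in
$n$, then with high probability different substrings of the input of equal
length have different fingerprints. Such a prime can be found with high
probability in $\Ot(1)$ time. Moving a window by one position updates its
fingerprint in constant time.

\paragraph{Hashing and tail bounds.}
A random polynomial of degree less than $\lambda$ over a field of order
$2^{\Oh(\log n)}$, with its values truncated, is a $\lambda$-wise independent hash
function from $\Oh(\log n)$-bit keys to strings of $\log n$ bits. For
$\lambda=\Oh(\log n)$ it takes $\Ot(1)$ space and evaluation time. If $Z$ is a sum
of $a$-wise independent indicator variables with $\mathbb{E}[Z]\le\mu$, then a
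union bound over the $a$-subsets gives
\begin{equation}\label{eq:tail}
\Pr[Z\ge a]\le \mu^a/a!\le(e\mu/a)^a .
\end{equation}
We also use $\sum_{i\le xk}\binom{k}{i}\le2^{H(x)k}$ for $0<x\le1/2$, where $H$ is
the binary entropy function.

\paragraph{The Walsh--Hadamard transform.}
For bit vectors, $\oplus$ is addition modulo $2$ and $|\cdot|$ is the Hamming
weight. Let $\F$ be a field of odd characteristic. For $V:\bits^\nu\to\F$, we have
\[
V(\alpha)=\sum_{\xi}\widehat V(\xi)(-1)^{\xi\cdot\alpha},
\qquad\text{where}\qquad
\widehat V(\xi)=2^{-\nu}\sum_{\alpha}V(\alpha)(-1)^{\xi\cdot\alpha}.
\]
The transform and its inverse take $\Oh(\nu2^\nu)$ field operations. Hence so does
the \emph{convolution} $\beta\mapsto\sum_{\Delta}U(\Delta)V(\beta\oplus\Delta)$ of
two functions $U$ and $V$.

\section{\LCS{} with Distinct Counting}\label{sec:strings}

The fingerprints of the windows of a text cannot be stored, but they can be
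generated one after another. The counting algorithm needs only this kind of
access.

\begin{definition}\label{def:rolling}
A sequence $X$ of $\Oh(\log n)$-bit keys is \emph{rolling} if each position has a
\emph{state} of $\Oh(1)$ words, the state of the first position is given, and the
state of position $i$ yields $X[i]$ and the state of position $i+1$ in $\Ot(1)$
time, with $\Oh(1)$ accesses to the input.
\end{definition}

The concatenation of two rolling sequences is rolling. So is an interval of a
rolling sequence, once a scan has found its first state. The remaining sections
prove the following lemma.

\begin{lemma}\label{lem:main}
Let $X$ be a rolling sequence of length at most $n$. Then $F_0(X)$ can be computed
with high probability (a) within the bounds of Theorem~\ref{thm:distinct}, and
(b) within the bounds of Theorem~\ref{thm:reads}.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:lcs}, \ref{thm:distinct}
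and~\ref{thm:reads}]
An array is a rolling sequence. For a string $S$ and a length $L$, let $X_L(S)$
be the sequence of fingerprints of its length-$L$ substrings. It is rolling after
$\Oh(n)$ time spent on the first fingerprint. In the absence of fingerprint
collisions, $F_0(X_L(S))$ is the number of distinct substrings of length $L$.

Two sequences $X$ and $X'$ share a key if and only if
$F_0(XX')<F_0(X)+F_0(X')$. Applied to $X_L(S_1)$ and $X_L(S_2)$, this tests
whether $S_1$ and $S_2$ have a common substring of length $L$. A binary search
finds the largest such $L$. To locate the substring, repeatedly replace
$X_L(S_1)$ by a half of it that still shares a key with $X_L(S_2)$, until one
position remains.

Similarly, $S$ has a repeated substring of length $L$ if and only if
$F_0(X_L(S))$ is smaller than the length of $X_L(S)$. For the largest such $L$, a
binary search finds the shortest prefix of $X_L(S)$ that contains a repeated key.
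Its last position starts a longest repeated substring.

Each algorithm makes $\Oh(\log n)$ scans and $\Oh(\log n)$ calls to
Lemma~\ref{lem:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:allspace}]
Take the constant $\delta<1$ corresponding to $\varepsilon=1/2$. If
$x\ge1-\delta$, then Theorem~\ref{thm:lcs} gives time
$\Ot(n^{2-x-(1-x)/2})$. Otherwise let $N=\lceil n^{x/(1-\delta)}\rceil\le n$. To
test whether two rolling sequences share a key, cut them into blocks of length
at most $N$ and test every pair of blocks. When the pairs are visited in two
nested loops, maintaining the first states of the blocks costs $\Ot(N)$ time per
pair. Lemma~\ref{lem:main}(a), applied to length $2N$ with $\tau=N^\delta$, tests
a pair in $\Ot(N^{1+\delta/2})$ time using $\Oh(N^{1-\delta})=\Oh(n^x)$ words.
Since $N=n^{\Omega(1)}$, the keys have $\Oh(\log N)$ bits and all the tests
succeed with high probability. The total time is
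$\Ot(n^2/N^{1-\delta/2})=\Ot(n^{2-x}/N^{\delta/2})$.
\end{proof}

\section{Counting with a Low-Degree Polynomial}\label{sec:poly}

Fix a nonempty rolling sequence $X$. By repeating its last key, we may assume
that its length is exactly $n$ and that $n$ is a power of two.

\paragraph{Parameters.}
The construction depends on positive integers $\kappa,w,\rho$ and $a$, which are
chosen in Sections~\ref{sec:eval} and~\ref{sec:reads}. Put
\[
\nu=4w^2\kappa,\qquad B=2^{\nu},\qquad K=2^{\kappa},\qquad R=2^{\rho},\qquad
h=\nu/\rho .
\]
Here $B$ is the number of rows, $K$ is the saving in space, and the polynomial
simulates $h$ rounds that each merge $R$ lists at a time. We require that
\begin{equation}\label{eq:req}
h\text{ is an integer bounded by a constant},\qquad\text{and}\qquad
B\le n^{1/10}.
\end{equation}
Note that $K,R\le B$. Let $\lambda=C\log n$, where the integer constant $C$ is
large enough for the desired error probability. Let $\mathcal P$ consist of the
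first $\log n$ primes larger than $\lambda$. These primes are odd, each is
$\Ot(1)$, and their product exceeds $n$. By the Chinese remainder theorem, it
suffices to compute $F_0(X)\bmod p$ for each $p\in\mathcal P$. We fix one such $p$.

Until the parameters are chosen, the powers of $\log n$ hidden in $\Ot$ depend on
them only through the constant bound on $h$.

\paragraph{The table.}
Cut $X$ into $B$ intervals of length $n/B$, called \emph{rows}, and label them by
$\alpha\in\bits^\nu$. One scan finds the first state of every row, and we store
these states. Choose a $\lambda$-wise independent hash function with $\log n$
output bits. The first $\log n-\nu$ bits of the hash value of a key are its
\emph{class}, and the other $\nu$ bits are its \emph{route}. Thus there are $n/B$
classes.

For a class $c$, a \emph{level} $0\le j\le h$, and strings
$u\in\bits^{\nu-j\rho}$ and $v\in\bits^{j\rho}$, let $Y_c(u,v)$ be the set of keys
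of class $c$ that occur in some row whose label starts with $u$, and whose route
starts with $v$.

\begin{lemma}\label{lem:load}
With high probability, every set $Y_c(u,v)$ has fewer than $\lambda$ keys.
\end{lemma}
\begin{proof}
At level $j$, the rows whose labels start with $u$ contain at most $R^jn/B$
distinct keys. Each of them belongs to $Y_c(u,v)$ with probability $(B/n)R^{-j}$.
By~\eqref{eq:tail}, the set has at least $\lambda$ keys with probability at most
$1/\lambda!$. There are $(h+1)n$ sets.
\end{proof}

The \emph{record} of a key is the bit $1$, followed by the key and its route. It
has $b=\Oh(\log n)$ bits. The \emph{empty record} consists of $b$ zeros. A
\emph{bucket} is a sequence of $\lambda$ records. It \emph{represents} a set of
keys if its nonempty records are exactly the records of these keys, each
appearing once.

The \emph{cell} $(\alpha,c)$ is the bucket that lists the distinct keys of class
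$c$ in row $\alpha$ in increasing order, padded with empty records or truncated to
length $\lambda$. In the event of Lemma~\ref{lem:load} nothing is truncated, and
the cells represent the sets of level $0$. To \emph{read} row $\alpha$ means to
generate its keys, hash and sort them, and write down its $n/B$ cells. This takes
$\Ot(n/B)$ time and space, and it always gives the same result. The \emph{column}
$\col_c\in\bits^{B\lambda b}$ is the concatenation of the cells $(\alpha,c)$ over
all $\alpha$. We regard bits as elements of $\F_p$.

\begin{lemma}\label{lem:poly}
Let $D=(5b\lambda(\max\mathcal P)^2)^h=\Ot(1)$. In $\Ot(BR^2)$ time one can sample
an arithmetic circuit over $\F_p$, with $\Ot(BR^2)$ binary addition and
multiplication gates, that computes a polynomial $\Phi$ of degree at most $D$
such that, with high probability,
\[
\sum_c\Phi(\col_c)\equiv F_0(X)\pmod p .
\]
\end{lemma}
\begin{proof}
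Assume the event of Lemma~\ref{lem:load}. Given $\col_c$, the circuit computes,
level by level, a bucket representing each set $Y_c(u,v)$. Its input provides
level $0$. The sets of level $h$ partition the distinct keys of class $c$, so we
let $\Phi$ be the sum of the first bits of all the records of level $h$.

We use the polynomials
\[
\zero(y)=1-y^{p-1},\qquad \eq(x,x')=\prod_k\bigl(1-(x[k]-x'[k])^2\bigr).
\]
The first is the indicator of $y=0$ on $\F_p$. The second is the indicator of
$x=x'$ on bit strings of equal length. Let $N=R\lambda$, and choose independent
uniform elements $\omega_{k,i}\in\F_p$ for $k\in[\lambda]$ and $i\in[N]$. The same
elements are used throughout the circuit.

\emph{One bucket.} Consider a set $Y_c(u,vv')$ of level $j+1$, where
$v'\in\bits^\rho$. Let $x_1,\dots,x_N$ be the records in the buckets of the $R$
sets $Y_c(uu',v)$ with $u'\in\bits^\rho$. The set $Y_c(u,vv')$ consists of those
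keys among $x_1,\dots,x_N$ whose route has $v'$ as its $(j+1)$st block of $\rho$
bits. Let $\bar x_i$ be the first bit of $x_i$ followed by this block. Define
\begin{align*}
\first_i&=\prod_{k=1}^{\lambda}\zero\Bigl(\sum_{i'<i}\omega_{k,i'}\,
\eq(x_i,x_{i'})\Bigr) &&(i\in[N]),\\
\keep_i&=\eq(\bar x_i,1v')\cdot\first_i &&(i\in[N]),\\
\out_t&=\sum_{i=1}^{N}\keep_i\cdot
\zero\Bigl(t-\sum_{i'\le i}\keep_{i'}\Bigr)\cdot x_i &&(t\in[\lambda]).
\end{align*}
The new bucket is $(\out_1,\dots,\out_\lambda)$.

\emph{Correctness.} Consider an ideal execution, in which $\first_i$ is replaced
by the indicator that no earlier record equals $x_i$. Then $\keep_i$ marks the
first occurrence of each key of $Y_c(u,vv')$. There are fewer than $\lambda<p$
marks, so counting them modulo $p$ is exact. Hence $\out_t$ is the $t$th marked
record, or the empty record if there is none. By induction on the level, all the
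buckets of the ideal execution are correct.

The ideal execution does not depend on the $\omega_{k,i}$. Apply the formula for
$\first_i$ to its records. If no earlier record equals $x_i$, the formula gives
$1$. Otherwise its $\lambda$ sums are independent and uniform in $\F_p$, so it
gives $0$ with probability $1-p^{-\lambda}$. Over all classes the formula is used
$hnN=\Ot(nR)$ times. Thus, with high probability, the actual and ideal executions
coincide on every column.

\emph{Degree and size.} Suppose that the bits of level $j$ have degree at most
$D_j$, where $D_0=1$. Then each $\eq$ has degree at most $2bD_j$, each $\first_i$
at most $2b\lambda pD_j$, and each $\keep_i$ at most $4b\lambda pD_j$. So the bits
of $\out_t$ have degree at most $p\cdot4b\lambda pD_j+D_j\le5b\lambda p^2D_j$.
This proves the degree bound. There are $hB$ buckets to compute, and each takes
$\Ot(N^2)=\Ot(R^2)$ gates.
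\end{proof}

The circuit defines $\Phi$ as a formal polynomial. We may therefore evaluate it,
with the same number of operations, on any input over an extension field of
$\F_p$.

\section{Expressing Columns by Nearby Rows}\label{sec:sketch}

\paragraph{Diagonals.}
Write each class as a pair $(g,\beta)$, where $\beta\in\bits^\nu$ and the
\emph{group} $g$ has $n/B^2$ possible values. For a group $g$, a bit position
$k\in[\lambda b]$ and an \emph{offset} $d\in\bits^\nu$, define the \emph{diagonal}
$V=V_{g,k,d}:\bits^\nu\to\F_p$ by
\[
V(\alpha)=\text{the $k$th bit of the cell }\bigl(\alpha,(g,\alpha\oplus d)\bigr).
\]
There are $\lambda bn/B=\Ot(n/B)$ diagonals. We use two facts about them.
\begin{enumerate}
\item Reading row $\alpha$ gives $V(\alpha)$ for every diagonal $V$.
\item The bits of $\col_{(g,\beta)}$ are the values $V_{g,k,d}(\beta\oplus d)$ over
all $k$ and $d$. Indeed, this value is the $k$th bit of the cell of that column
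in row $\beta\oplus d$.
\end{enumerate}
Passing from rows to columns therefore amounts to shifting each diagonal by its
offset. The next lemma replaces an arbitrary shift by short shifts and a few
Fourier coefficients. Let $r=\nu/w=4w\kappa$, and call $\Delta\in\bits^\nu$ a
\emph{displacement} if $|\Delta|\le r$.

\begin{lemma}\label{lem:shift}
For every $d\in\bits^\nu$ one can compute, in $\Ot(B)$ time, functions
$c_d,f_d:\bits^\nu\to\F_p$ with the following properties. The function $c_d$ is
nonzero only on displacements, $f_d$ has at most $B/K$ nonzero values, and for all
$V:\bits^\nu\to\F_p$ and $\beta\in\bits^\nu$,
\begin{equation}\label{eq:shift}
V(\beta\oplus d)=\sum_{|\Delta|\le r}c_d(\Delta)V(\beta\oplus\Delta)
+\sum_{\xi}f_d(\xi)\widehat V(\xi)(-1)^{\xi\cdot\beta}.
\end{equation}
\end{lemma}
\begin{proof}
Let $t(\xi)$ be the number of coordinates in which both $\xi$ and $d$ equal $1$.
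Put $t_0=\lceil(|d|-r)/2\rceil$ and
\[
P(\xi)=(-1)^{t_0}\sum_{j=0}^{r}(-2)^j\binom{t(\xi)-t_0}{j},
\]
where $\binom{y}{j}=y(y-1)\cdots(y-j+1)/j!$ is an integer for every integer $y$.
If $|t(\xi)-|d|/2|\le r/2$, then $0\le t(\xi)-t_0\le r$, and the binomial theorem
gives $P(\xi)=(-1)^{t(\xi)}=(-1)^{\xi\cdot d}$. By Hoeffding's inequality, the
fraction of vectors $\xi$ that violate this condition is at most
\[
2e^{-r^2/(2\nu)}=2e^{-2\kappa}\le1/K .
\]

By Vandermonde's identity, $P$ is an integer combination of the functions
$\binom{t(\xi)}{i}$ with $i\le r$. The $i$th of these is an elementary symmetric
polynomial of degree $i$ in some of the bits of $\xi$. So $P$ is a multilinear
polynomial of degree at most $r$ with integer coefficients. Reduce it modulo the
odd prime $p$. Substituting $\xi[k]=(1-(-1)^{\xi[k]})/2$ shows that
$\widehat P(\Delta)=0$ whenever $|\Delta|>r$.

Set $c_d=\widehat P$ and $f_d(\xi)=(-1)^{\xi\cdot d}-P(\xi)$. These functions have
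the required supports, and they are computed by tabulating $P$ and applying one
transform. Finally,
\[
\sum_\Delta c_d(\Delta)V(\beta\oplus\Delta)
=\sum_\xi P(\xi)\widehat V(\xi)(-1)^{\xi\cdot\beta}
\qquad\text{and}\qquad
V(\beta\oplus d)=\sum_\xi(-1)^{\xi\cdot d}\widehat V(\xi)(-1)^{\xi\cdot\beta}.
\]
Subtracting the first identity from the second gives~\eqref{eq:shift}.
\end{proof}

\paragraph{The sketch.}
We store all the functions $c_d$ and $f_d$, together with lists of their supports,
in $\Oh(B^2)$ words. The \emph{sketch} contains, for every diagonal $V$ with offset
$d$, the coefficients $\widehat V(\xi)$ for which $f_d(\xi)\ne0$. It occupies
$\Ot(n/B)\cdot B/K=\Ot(n/K)$ words.

\begin{lemma}\label{lem:sketch}
The sketch can be computed in $\Ot(n)$ time using $\Ot(n/K)$ words.
\end{lemma}
\begin{proof}
Write $\xi=(\xi',\xi'')$, where $\xi'$ consists of the first $\kappa$ bits. Then
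\[
\widehat V(\xi)=B^{-1}\sum_{\gamma\in\bits^\kappa}(-1)^{\xi'\cdot\gamma}
\sum_{\alpha''}V(\gamma,\alpha'')(-1)^{\xi''\cdot\alpha''}.
\]
For each $\gamma$ in turn, read the $B/K$ rows whose labels start with $\gamma$.
For each diagonal, one transform of length $B/K$ gives the inner sums for all
$\xi''$. Add the resulting terms to the at most $B/K$ coefficients kept for that
diagonal. Each of the $K$ values of $\gamma$ takes $\Ot(n/K)$ time and space.
\end{proof}

\section{Evaluation in Small Space}\label{sec:eval}

Identity~\eqref{eq:shift} involves too many rows to be used directly. In this
section we deform it into several expressions that each involve few rows.

\subsection{Choosing the Views}

Partition the $\nu$ coordinates into $\kappa$ parts of size $4w^2$. A \emph{view}
is a set $J$ that contains one coordinate from each part. A displacement is
\emph{bad} for $J$ if it has at least $a$ ones in $J$. Let $m=D\lambda=\Ot(1)$,
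and choose independent uniform views $J_1,\dots,J_m$. Our last requirement on the
parameters is
\begin{equation}\label{eq:req2}
\Bigl(\frac{e\kappa}{wa}\Bigr)^{a}\le\frac1{2m}.
\end{equation}

\begin{lemma}\label{lem:views}
With high probability, every displacement is bad for fewer than $\lambda$ of the
views $J_1,\dots,J_m$.
\end{lemma}
\begin{proof}
Fix a displacement. Its number of ones in a random view is a sum of independent
indicator variables, with mean at most $r/(4w^2)=\kappa/w$. By~\eqref{eq:tail}
and~\eqref{eq:req2}, it is bad for a random view with probability at most
$1/(2m)$. It is therefore bad for at least $\lambda$ views with probability at
most $\binom m\lambda(2m)^{-\lambda}\le2^{-\lambda}$. There are at most $B\le n$
displacements.
\end{proof}

Let $\F$ be the smallest extension of $\F_p$ with more than $m$ elements. Its
order is at most $pm=\Ot(1)$, so it can be constructed by exhaustive search and
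its operations take $\Ot(1)$ time. Fix distinct nonzero elements
$z_1,\dots,z_m\in\F$. For each displacement $\Delta$, let
\[
\pi_\Delta(z)=\prod_{j\,:\,\Delta\text{ is bad for }J_j}(1-z/z_j).
\]
For a diagonal $V$ with offset $d$, and for $\beta\in\bits^\nu$, define the
following polynomial in $z$:
\begin{equation}\label{eq:curve}
V^{z}(\beta)=\sum_{|\Delta|\le r}\pi_\Delta(z)\,c_d(\Delta)\,V(\beta\oplus\Delta)
+\sum_{\xi}f_d(\xi)\widehat V(\xi)(-1)^{\xi\cdot\beta}.
\end{equation}
Let $\col^z_{(g,\beta)}$ be obtained from $\col_{(g,\beta)}$ by replacing each bit
$V_{g,k,d}(\beta\oplus d)$ with $V_{g,k,d}^z(\beta)$. Finally, put
\[
G(z)=\sum_{g,\beta}\Phi\bigl(\col^z_{(g,\beta)}\bigr)\in\F[z].
\]

\begin{lemma}\label{lem:interpolation}
With high probability, $\deg G<m$ and $G(0)=F_0(X)\bmod p$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:views}, every $\pi_\Delta$ has degree less than $\lambda$, and
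hence so does every $V^z(\beta)$. Thus $\deg G\le D(\lambda-1)<m$. Since
$\pi_\Delta(0)=1$, Lemma~\ref{lem:shift} gives $V^0(\beta)=V(\beta\oplus d)$.
Therefore $\col^0_c=\col_c$ for every class $c$, and Lemma~\ref{lem:poly} gives
the value of $G(0)$.
\end{proof}

\subsection{Evaluating One View}

Let $A=\sum_{i<a}\binom{\kappa}{i}$ be the number of vectors in $\bits^\kappa$ of
weight less than $a$.

\begin{lemma}\label{lem:oneview}
Given the sketch and $j\in[m]$, the value $G(z_j)$ can be computed in
$\Ot(n(A+R^2))$ time, with $\Oh(nA)$ accesses to the input, using $\Ot(n/K)$ words.
\end{lemma}
\begin{proof}
First tabulate $\pi_\Delta(z_j)$ for all displacements, in $\Ot(B)$ time. Put
$U_d(\Delta)=\pi_\Delta(z_j)c_d(\Delta)$ for displacements $\Delta$, and
$U_d(\Delta)=0$ for all other vectors. Write each vector $x\in\bits^\nu$ as
$(x',x'')$, where $x'$ is its restriction to $J_j$. The definition of
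$\pi_\Delta$ ensures that
\[
U_d(\Delta',\Delta'')=0\qquad\text{whenever }|\Delta'|\ge a .
\]
We process one \emph{batch} for each $\gamma\in\bits^\kappa$. It consists of the
classes $(g,\beta)$ with $\beta'=\gamma$. For this batch we compute
$V^{z_j}(\gamma,\beta'')$ for all diagonals $V$ and all $\beta''$. These are
$\Ot(n/K)$ field elements. We treat the two sums in~\eqref{eq:curve} separately.

\emph{The first sum} equals
\[
\sum_{|\Delta'|<a}\ \sum_{\Delta''}U_d(\Delta',\Delta'')\,
V(\gamma\oplus\Delta',\,\beta''\oplus\Delta'').
\]
For each of the $A$ vectors $\Delta'$ in turn, read the $B/K$ rows $\alpha$ with
$\alpha'=\gamma\oplus\Delta'$. They provide the function
$V(\gamma\oplus\Delta',\cdot)$ for all diagonals at once. For each diagonal, the
inner sum is a convolution of length $B/K$, which we compute and add to a running
total. The rows are then discarded. One vector $\Delta'$ takes $\Oh(n/K)$ accesses
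and $\Ot(n/K)$ time and space.

\emph{The second sum} equals
\[
\sum_{\xi''}(-1)^{\xi''\cdot\beta''}
\sum_{\xi'}f_d(\xi',\xi'')\,\widehat V(\xi',\xi'')\,(-1)^{\xi'\cdot\gamma}.
\]
For one diagonal, a pass over its at most $B/K$ coefficients in the sketch gives
the inner sums for all $\xi''$. A transform of length $B/K$ then gives the outer
sums for all $\beta''$. Over all diagonals this takes $\Ot(n/K)$ time.

We now hold $\col^{z_j}_c$ for each of the $n/(BK)$ classes $c$ in the batch. We
evaluate $\Phi$ on them one at a time and add the results to an accumulator. This
takes $\Ot(nR^2/K)$ time and $\Ot(BR^2)$ additional words. By~\eqref{eq:req}, we
have $BR^2\le B^3\le n/K$. Only the accumulator is carried to the next batch, and
summing over the $K$ batches gives the stated bounds.
\end{proof}

\subsection{The Algorithm and Its Complexity}

The algorithm chooses the hash function and the views, and stores the first
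state of each row. Then, for each $p\in\mathcal P$, it does the following.
\begin{enumerate}
\item Sample $\Phi$, tabulate the functions $c_d$ and $f_d$, and compute the
sketch.
\item Compute $G(z_1),\dots,G(z_m)$ by Lemma~\ref{lem:oneview}.
\item Interpolate a polynomial of degree less than $m$ through these values, and
evaluate it at $0$.
\end{enumerate}
By Lemma~\ref{lem:interpolation} and a union bound over $\mathcal P$, with high
probability the results are the residues of $F_0(X)$, and they determine it.
Both $m$ and $|\mathcal P|$ are $\Ot(1)$. The tables, the circuit and all the random
choices take $\Ot(B^3)\le\Ot(n/K)$ time and space. We have proved the following.

\begin{lemma}\label{lem:general}
If the parameters satisfy~\eqref{eq:req} and~\eqref{eq:req2}, then $F_0(X)$ can be
computed with high probability in $\Ot(n(A+R^2))$ time, with $\Ot(nA)$ accesses to
the input, using $\Ot(n/K)$ words.
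\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:main}(a)]
Given $\varepsilon$, fix an integer $w\ge12$ with $H(6/w)\le\varepsilon/2$. For
small $\varepsilon$ one can take $w=\Oh(\varepsilon^{-1}\log\varepsilon^{-1})$. Put
$\delta=1/(100w^2)$. For $1\le\tau\le n^\delta$, set
\[
\rho=\Bigl\lceil\max\Bigl\{\frac2w\log\tau,\ C'\log\log n\Bigr\}\Bigr\rceil,
\qquad \kappa=w\rho,\qquad a=6\rho,
\]
where $C'$ is a sufficiently large constant. Then $h=4w^3$ is a constant
independent of $C'$. Consequently, the powers of $\log n$ in the bound on $m$ and
in Lemma~\ref{lem:general} are independent of $C'$ as well.

We have $K=2^{w\rho}=\Ot(\tau^2)$, so $B=K^{4w^2}=\Ot(n^{0.08})$
and~\eqref{eq:req} holds. The left side of~\eqref{eq:req2} is
$(e/6)^{6\rho}\le2^{-\rho}\le(\log n)^{-C'}$, so~\eqref{eq:req2} holds when $C'$ is
large enough.

Since $\sqrt K\ge\tau$ and $\sqrt K\ge2^\rho\ge(\log n)^{C'}$, we have
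$K\ge\tau(\log n)^{C'}$. The space $\Ot(n/K)$ is therefore $\Oh(n/\tau)$ when $C'$
is large enough. Finally, $A\le K^{H(6/w)}$ and $R^2=K^{2/w}\le K^{H(6/w)}$. Hence
the time is $\Ot(nK^{\varepsilon/2})=\Ot(n\tau^{\varepsilon})$.
\end{proof}

\section{Even Fewer Accesses to the Input}\label{sec:reads}

If $w$ is much larger than $\kappa$, then a displacement usually has no ones at
all in a random view. The threshold $a$ can then be a constant, and each row is
read only polylogarithmically many times.

\begin{proof}[Proof of Lemma~\ref{lem:main}(b)]
Set $\kappa=\lfloor\log^{1/6}n\rfloor$ and $w=\kappa^2$, so that
$\nu=4\kappa^5=o(\log n)$. Set $\rho=\nu$. Then $h=1$ and $R=B=n^{o(1)}$,
so~\eqref{eq:req} holds. For $a\ge3$, the left side of~\eqref{eq:req2} is at most
$\kappa^{-a}$. Since $m=\Ot(1)$, a sufficiently large constant $a$
satisfies~\eqref{eq:req2}, and then $A\le(\kappa+1)^a=\Ot(1)$.
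Lemma~\ref{lem:general} gives $\Ot(n)$ accesses, $n^{1+o(1)}$ time, and
$\Ot(n/2^\kappa)=n/2^{\Omega(\log^{1/6}n)}$ words.
\end{proof}

\appendix
\section{Comparison with Earlier Algorithms}\label{app:table}

Table~\ref{tbl} lists running times with $\Oh(n/\tau)$ words of working space,
omitting polylogarithmic factors. The length of the longest common substring is
denoted by $L$. The new bounds hold for every $\varepsilon>0$ and all
$\tau\le n^{\delta}$, where $\delta>0$ depends on $\varepsilon$.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|l|c|}
\hline
Problem & Time & Type & Reference\\
\hline
Longest common substring & $n\tau$ & deterministic & \cite{KSV14}\\
 & $n\tau/L+n$ & deterministic & \cite{BGKK20}\\
 & $n\tau^{\varepsilon}$ & Monte Carlo & \textbf{new}\\
\hline
Element distinctness & $n\tau$ & deterministic & \cite{PR98}\\
 & $n\sqrt\tau$ & Monte Carlo & \cite{BCM13,LZ23}\\
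 & $n\tau^{\varepsilon}$ & Monte Carlo & \textbf{new}\\
\hline
Number of distinct elements & $n\tau$ & deterministic & \cite{PR98}\\
 & $n\tau^{\varepsilon}$ & Monte Carlo & \textbf{new}\\
\hline
\end{tabular}
\caption{Time-space trade-offs on read-only input.}\label{tbl}
\end{table}

\end{document}
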